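\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,mathtools}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\begin{document}
\title{Separation in the Zero Viscosity Limit of Steady Navier-Stokes Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the zero viscosity limit with no-slip boundary condition fails for steady planar flows in smooth domains. The fluid is subject to a linear friction and is driven along a periodic channel by a constant force, or around a ring-shaped container by the analogous force. The Euler equation then has exactly one classical steady solution, the potential flow. Suppose that the walls are neither parallel lines nor concentric circles, and that the friction is below a threshold depending only on the domain. We show that every steady Navier-Stokes solution stays at a fixed $L^2$ distance from the potential flow, whatever the viscosity. Its flow rate falls short by a fixed fraction, and at small viscosity its boundary layer leaves the wall by a fixed distance. The energy dissipation nevertheless vanishes at Prandtl's rate, so Kato's Criterion is not sufficient for convergence in the stationary problem. Nothing is assumed about the structure of the boundary layer.
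\end{abstract}

\tableofcontents

\addcontentsline{toc}{section}{Introduction}
\section*{Introduction}

Prandtl \cite{prandtl} made two claims about a slightly viscous fluid that sticks to a wall. The first is that viscosity matters only in a layer of width $\nu^{1/2}$. The second is that this layer can separate under an adverse pressure gradient, so that the flow does not approach the smooth solution of the Euler equation however small $\nu$ is. The second claim is the accepted explanation of d'Alembert's paradox. For the initial value problem, Kato \cite{kato} showed that convergence to a smooth Euler flow is equivalent to the vanishing of the energy dissipation in a strip of width $\nu$. Goodair and Crisan \cite{gc} extended this criterion to stochastic flows. They single out the underlying question, whether no-slip flows converge to the Euler flow at all, as a fundamental open problem.

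The rigorous theory of separation has so far concerned the Prandtl equation. Its steady solutions do separate under an adverse pressure gradient, as shown by Dalibard and Masmoudi \cite{dm} and Shen, Wang and Zhang \cite{swz}. The approximation breaks down at that very point, so these results leave open whether the Navier-Stokes flow departs from the Euler flow. For the full equations, steady attached layers have been constructed in many settings \cite{fglt,gvm,gi,im}, and Gui, Xie and Xu \cite{gxx} classify the classical steady limits in certain geometries. In the time-dependent problem, instabilities destroy Prandtl's expansion in $L^\infty$ \cite{gn}, and there is an upper bound on the possible discrepancy in $L^2$ \cite{vy}. Simulations have been read both against convergence \cite{nvy} and in favour of it \cite{cb}. We know of no earlier proof that the limit fails in the energy norm, for a fixed smooth impermeable wall and a fixed smooth force.

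We give such a proof for the stationary problem. Our equation is
\begin{equation}\label{NS}
u\cdot\nabla u-\nu\Delta u+\alpha u+\nabla p=\alpha\bar u,\qquad \operatorname{div}u=0,\qquad u|_{\partial\OO}=0,
\end{equation}
where $\OO$ is a periodic channel or a doubly connected planar domain, and $\bar u$ is the potential flow through $\OO$ with unit flow rate. In a channel the force $\alpha\bar u$ is a constant force, up to a gradient. The friction $\alpha u$ is the usual Ekman term of two dimensional models \cite{bct,cr}. It gives the inviscid limit an unambiguous target: $\bar u$ is the only classical steady solution of the corresponding Euler equation, and it attracts all the time-dependent ones. Without walls, or with stress-free walls, the long time behaviour of damped flows is known to pass to the inviscid limit \cite{bf,ciz,cr}.

The main result, Theorem \ref{main}, is that with no-slip walls it does not. Unless $\OO$ is a straight channel or a circular annulus, there are $\alpha_0,c>0$ such that
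\[
\norm{u-\bar u}_{L^2}\geq c\qquad\text{for all }0<\alpha\leq\alpha_0,\text{ all }\nu>0\text{ and all solutions }u\text{ of \eqref{NS}}.
\]
In particular one may fix $\alpha$ and let $\nu\to0$. At the same time $\nu\norm{\nabla u}_{L^2}^2\leq C\sqrt{\alpha\nu}$, so the failure is not caused by anomalous dissipation. The theorem concerns steady flows, and does not decide Kato's question on a finite time interval.

The heuristic is an energy count. Friction sets the width of the boundary layer at $\sqrt{\nu/\alpha}$, and such a layer dissipates $\sqrt{\alpha\nu}$. A pressure gradient along the wall requires a sublayer which dissipates $\sqrt\nu$. For small $\alpha$ this is too much, so the wall pressure must be almost constant, whereas that of $\bar u$ is not. The difficulty is that the layer may contain reversed flow, chains of small eddies and spots of very high speed, any of which might carry it past the pressure rise. These must be controlled without losing even a logarithm of $\nu$. We do so through three observations.
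\begin{enumerate}
\item With $\omega$ the vorticity and $\psi$ the stream function, $\omega-\frac{\alpha}{\nu}\psi$ solves an advection-diffusion equation with no source and no damping. Its level curves limit its oscillation along any streamline.
\item The no-slip condition bounds the integral of $\abs{u}^2$ along the streamlines near the wall. High speeds therefore carry little circulation.
\item The momentum balance can be cut off along streamlines, where the Reynolds stress does not appear.
\end{enumerate}

Averaging over closed streamlines goes back to Batchelor \cite{batchelor} and Rhines and Young \cite{ry}. The use of level curves of the vorticity and of the Bernoulli function is due to Gilbarg and Weinberger \cite{gw} and Amick \cite{amick88}, and is central in Korobkov, Pileckas and Russo \cite{kpr}. That an Euler flow in $W^{1,2}_0$ has constant pressure on each wall was shown by Kapitanskii and Piletskas \cite{kp} and Amick \cite{amick84}. Our Theorem \ref{wall} is a statement of this kind in a regime where the Dirichlet integral is unbounded.

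The paper has four parts.
\begin{itemize}
\item Section \ref{s1} sets up the problem, records the basic identities and states two a priori estimates.
\item Section \ref{s2} states the main result and deduces it from these estimates.
\item Section \ref{s3} proves the two estimates.
\item Section \ref{s4} is an appendix listing the standard results that we use.
\end{itemize}

\section{Preliminaries}\label{s1}

\subsection{Elementary Notation}

Throughout, $\OO$ is a smooth bounded domain whose boundary consists of two closed curves $S_0,S_1$, the \emph{walls}. It lies either in $\R^2$, or in the flat cylinder $(\R/\mathbb Z)\times\R$ with both walls winding around the cylinder. We call $\OO$ \emph{symmetric} if the walls are concentric circles or parallel straight lines.

A Jordan curve in $\OO$ is \emph{essential} if it separates the walls. Otherwise it is \emph{contractible} and bounds a disc in $\OO$. Essential curves have length at least some $\ell_0>0$, and disjoint ones are ordered from $S_0$ to $S_1$.

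We write $\norm{\cdot}$ for the norm of $L^2(\OO)$ and $\nabla^\perp=(-\partial_2,\partial_1)$. Integrals with no stated domain are over $\OO$, and integrals over curves are with respect to arc length. The constants $C,c$ depend only on $\OO$ unless indicated otherwise. We set
\[
\eps:=\sqrt{\nu/\alpha},\qquad\text{and assume throughout that }0<\alpha\leq1,\quad\nu>0.
\]

\subsection{The Euler Flow}

Let $\bar\psi$ be the harmonic function equal to $0$ on $S_0$ and $1$ on $S_1$. Define $\bar u:=\nabla^\perp\bar\psi$ and $\kappa:=\norm{\bar u}^2$. The circulation of $\bar u$ is $\pm\kappa$ on essential curves and $0$ on contractible ones. By Green's formula,
\begin{equation}\label{green}
\int\nabla\bar\psi\cdot\nabla\Psi=\kappa\left(\Psi|_{S_1}-\Psi|_{S_0}\right)
\end{equation}
for every Lipschitz function $\Psi$ which is constant on each wall. In a channel, the constant field $e_1$ differs from $\pm\bar u/\kappa$ by a gradient.

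\begin{proposition}\label{euler}
The field $\bar u$ is a steady solution of
\[
\partial_tv+v\cdot\nabla v+\alpha v+\nabla q=\alpha\bar u,\qquad\operatorname{div}v=0,\qquad v\cdot n|_{\partial\OO}=0.
\]
Every solution which is $C^1$ on $[0,\infty)\times\overline\OO$ satisfies $\norm{v(t)-\bar u}=O(e^{-\alpha t})$. In particular $\bar u$ is the only steady solution in $C^1(\overline\OO)$.
\end{proposition}

\begin{proof}
The first claim holds with $q=-\abs{\bar u}^2/2$. The vorticity of $v$ is transported and multiplied by $e^{-\alpha t}$. The circulation of $v-\bar u$ on $S_0$ decays at the same rate, because the tangential part of $v\cdot\nabla v$ on a wall is the derivative of $\abs v^2/2$. A divergence-free field tangent to the boundary is controlled in $L^2$ by its vorticity and this circulation.
\end{proof}

\begin{lemma}\label{rigid}
The field $\bar u$ has no zero in $\overline\OO$. If $\abs{\bar u}$ is constant on each wall then $\OO$ is symmetric.
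\end{lemma}

\begin{proof}
The universal cover of $\OO$ is the image of the strip $\{0<\operatorname{Im}w<1\}$ under a conformal map $z(w)$ with $\bar\psi=\operatorname{Im}w$. The derivative $z'$ is periodic, and is smooth and nonzero up to the boundary. Moreover $\abs{\bar u}=1/\abs{z'}$. If this is constant on each edge, the bounded harmonic function $\log\abs{z'}$ is affine in $\operatorname{Im}w$. Then $z'=Ae^{i\beta w}$ with $\beta\in\R$, so the walls are parallel lines if $\beta=0$ and concentric circles otherwise.
\end{proof}

\subsection{Steady Solutions and their Streamlines}

Let $W^{1,2}_\sigma$ denote the divergence-free fields in $W^{1,2}_0(\OO;\R^2)$. A \emph{steady solution} is a weak solution $u\in W^{1,2}_\sigma$ of \eqref{NS}. Steady solutions exist for all $\alpha,\nu$ and are smooth on $\overline\OO$, as is their pressure (Lemma \ref{standard}). They are not assumed to be unique.

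Write $u=\nabla^\perp\psi$ with $\psi=0$ on $S_0$. The \emph{flow rate} is the constant $F:=\psi|_{S_1}$, and the vorticity is $\omega=\Delta\psi$, with $\norm\omega=\norm{\nabla u}$. In terms of $H:=p+\abs u^2/2$, equation \eqref{NS} reads
\begin{equation}\label{bern}
\nabla H=\omega\nabla\psi+\nu\nabla^\perp\omega-\alpha(u-\bar u).
\end{equation}
Its curl is $\alpha\omega+u\cdot\nabla\omega=\nu\Delta\omega$.

A \emph{first integral} is a Lipschitz function $\chi$ with $u\cdot\nabla\chi=0$ almost everywhere. Multiplying \eqref{bern} by $\chi u$ and integrating gives
\begin{equation}\label{energy}
\int\chi\left(\abs u^2+\eps^2\omega^2\right)=\int\chi\,\nabla\bar\psi\cdot\nabla\psi-\eps^2\int\omega\,\nabla\chi\cdot\nabla\psi.
\end{equation}
If $\theta$ is a first integral vanishing near the walls, multiplying the vorticity equation by $\theta^2\omega$ gives
\begin{equation}\label{enstrophy}
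\norm{\theta\omega}^2+\eps^2\norm{\nabla(\theta\omega)}^2=\eps^2\norm{\omega\nabla\theta}^2.
\end{equation}
The choice $\chi=1$ in \eqref{energy}, together with \eqref{green}, yields
\begin{equation}\label{balance}
\norm u^2+\eps^2\norm{\nabla u}^2=\kappa F,\qquad\text{and so}\qquad\norm{u-\bar u}^2\leq\kappa(1-F).
\end{equation}
As $\bar u$ is not a gradient, $u\neq0$. Hence $0<F\leq1$.

The key unknown is
\[
\zeta:=\omega-\eps^{-2}\psi.
\]
With $B:=H-\psi^2/(2\eps^2)$, equation \eqref{bern} and its curl become
\begin{equation}\label{zeta}
\nabla B=\zeta\nabla\psi+\nu\nabla^\perp\zeta+\alpha\bar u,\qquad u\cdot\nabla\zeta=\nu\Delta\zeta.
\end{equation}
In particular $\zeta$ obeys the maximum and minimum principles on every subdomain.

By Sard's theorem almost every $t$ is a regular value of $\psi$ on $\overline\OO$. The values $0$ and $F$ are not, as $u$ vanishes on the walls. For regular $t$, the set $\{\psi=t\}$ is a finite union of disjoint smooth Jordan curves in $\OO$, which we call the \emph{streamlines of level $t$}. Between two essential streamlines, or walls, lies an essential streamline of each intermediate regular level. Integrating \eqref{zeta} around a streamline $\sigma$ gives
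\begin{equation}\label{flux}
\int_\sigma\partial_n\zeta=\begin{cases}0&\text{if $\sigma$ is contractible},\\-\kappa\eps^{-2}&\text{if $\sigma$ is essential and $n$ points towards }S_1.\end{cases}
\end{equation}

\begin{remark}
Reflection in a line maps a steady solution to a steady solution on the reflected domain, and replaces $\psi,\bar\psi$ by $F-\psi,1-\bar\psi$. Each statement about $S_0$ therefore has a counterpart for $S_1$.
\end{remark}

\subsection{A Priori Estimates}

\begin{definition}
A \emph{collar} of level $t_*>0$ is the open region $\I$ between $S_0$ and an essential streamline of level $t_*$. For $M\geq1$ it is an \emph{$M$-collar} if
\[
\int_\I\abs u^2\leq M\eps\qquad\text{and}\qquad\norm{\nabla u}^2\leq M\eps^{-1}.
\]
\end{definition}

A collar need not be thin, and $\psi$ may take any value in it. The next lemma uses the no-slip condition to limit high speeds there.

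\begin{lemma}\label{cubic}
Let $\I$ be an $M$-collar of level $t_*$. For every interval $J\subset(-\infty,t_*)$,
\[
\int_{\I\cap\{\psi\in J\}}\abs u^3\leq3M\abs J.
\]
\end{lemma}

\begin{proof}
For regular $t<t_*$, apply the divergence theorem to $\abs u\nabla\psi$ on $\I\cap\{\psi<t\}$. The field vanishes on $S_0$, so
\[
\int_{\I\cap\{\psi=t\}}\abs u^2\leq3\int_\I\abs u\abs{\nabla u}\leq3M.
\]
Now integrate over $t\in J$ with the coarea formula.
\end{proof}

The following two propositions are proved in Section \ref{s3}.

\begin{proposition}\label{gradient}
Let $\I$ be an $M$-collar of level $t_*$. Let $d=\mu\sqrt M\eps$ with $0<\mu\leq1$, and suppose that $[t_0-2d,t_0+2d]\subset(-\infty,t_*)\setminus\{0\}$. Then
\begin{equation}\label{gradest}
\int_{\I\cap\{\abs{\psi-t_0}<d\}}\abs{\nabla\zeta}^2\leq C\mu^{-12}M^{3/2}\eps^{-3}.
\end{equation}
If $t_0>0$ and $\mu=1$, then $\I$ contains an essential streamline, of level within $d$ of $t_0$, on which $\abs\omega\leq C\sqrt M\eps^{-1}$. The constants do not depend on $M$.
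\end{proposition}

\begin{proposition}\label{dissipation}
There is an $M_0\geq1$, depending only on $\OO$, such that every steady solution satisfies $\norm{\nabla u}^2\leq M_0\eps^{-1}$. If $F\geq8\eps$ then there is also an $M_0$-collar of level at least $\eps$.
\end{proposition}

\section{The Zero Viscosity Limit}\label{s2}

\subsection{The Main Result}

To describe separation, let $s:=\min(\abs\psi,\abs{\psi-F})$. Define the \emph{wall layer} $\mathcal W$ as the union of those connected components of $\{s\leq\eps^{1/5}\}\subset\overline\OO$ which contain a wall. It consists of fluid that is cut off from a wall by a vanishingly small flux.

\begin{theorem}\label{main}
Suppose that $\OO$ is not symmetric. There are $\alpha_0,c>0$, depending only on $\OO$, such that for $0<\alpha\leq\alpha_0$ every steady solution has the following properties.
\begin{enumerate}
\item\label{i1} For every $\nu>0$, $\norm{u-\bar u}\geq c$ and $F\leq1-c$.
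\item\label{i2} If $\nu\leq\nu_0(\alpha,\OO)$, the wall layer contains a point at distance at least $c$ from $\partial\OO$.
\item\label{i3} For every $\nu>0$, $\nu\norm{\nabla u}^2\leq M_0\sqrt{\alpha\nu}$.
\end{enumerate}
\end{theorem}

\begin{remark}
Since $\int u\cdot\bar u=\kappa F$, Item \ref{i1} excludes even weak convergence to $\bar u$ along a subsequence. The hypothesis on $\OO$ is sharp. In a symmetric domain the solution of the linear problem is a parallel or circular flow, which solves \eqref{NS} and converges to $\bar u$ as $\nu\to0$.
\end{remark}

Item \ref{i3} is contained in Proposition \ref{dissipation}. Item \ref{i1} rests on the next estimate, which holds in every $\OO$. For $\phi\in C^\infty(\overline\OO)$ and $b:=\nabla^\perp\phi$, put
\[
\mathcal P_\phi(v):=\int v\cdot(v\cdot\nabla b).
\]
We stress that $b$ need not be tangent to the walls. For a classical steady Euler flow, $\mathcal P_\phi$ pairs $\phi$ with the tangential derivative of the wall pressure. In particular, integrating by parts twice,
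\begin{equation}\label{Pbar}
\mathcal P_\phi(\bar u)=-\frac12\int_{\partial\OO}\abs{\bar u}^2\,b\cdot n=\frac12\int_{\partial\OO}\abs{\bar u}^2\,\partial_\tau\phi,\qquad\tau=n^\perp.
\end{equation}

\begin{theorem}\label{wall}
For $\alpha\leq\frac12$, every steady solution and every $\phi\in C^\infty(\overline\OO)$ satisfy
\[
\abs{\mathcal P_\phi(u)}\leq C\norm\phi_{C^2}\left(\abs{\log\alpha}^{-1/3}+\eps\right).
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}, Item \ref{i1}]
By Lemma \ref{rigid} and \eqref{Pbar}, we can fix $\phi$ with $\mathcal P_\phi(\bar u)=1$. Theorem \ref{wall} provides $\alpha_0,\eps_0>0$ such that $\abs{\mathcal P_\phi(u)}\leq\frac12$ whenever $\alpha\leq\alpha_0$ and $\eps\leq\eps_0$. As $\norm u^2\leq\kappa$, we then have
\[
\tfrac12\leq\abs{\mathcal P_\phi(u)-\mathcal P_\phi(\bar u)}\leq C\norm{u-\bar u}.
\]
If instead $\eps>\eps_0$, then by \eqref{balance} $u$ lies in a fixed closed ball of $W^{1,2}_0$. This ball is compact in $L^2$ and does not contain $\bar u$, which is nonzero on the walls. Thus $\norm{u-\bar u}\geq c$ in both cases. The bound on $F$ follows from \eqref{balance}, after decreasing $c$.
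\end{proof}

\subsection{Proof of the Wall Pressure Estimate}

\begin{proof}[Proof of Theorem \ref{wall}]
If $F<8\eps$ then $\norm u^2\leq8\kappa\eps$ and there is nothing to prove. Suppose that $F\geq8\eps$, so that $\eps\leq\frac18$, and let $\I$ be the $M_0$-collar of Proposition \ref{dissipation}. By a partition of unity and reflection, we may assume that $\phi$ vanishes near $S_1$ and that $\norm\phi_{C^2}\leq1$.

Fix an integer $n\geq1$. Among the $n$ values $m=2^{-k}\eps$, $3\leq k\leq n+2$, there is one for which
\begin{equation}\label{shell}
\int_{\I\cap\{m\leq\abs\psi<2m\}}\abs u^2\leq\frac{M_0\eps}{n}.
\end{equation}
Let $\eta_0$ be a fixed smooth function with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Set $\eta=\eta_0(\psi/m)$ in $\I$ and $\eta=0$ in the rest of $\OO$. Then $\eta$ is a smooth first integral, equal to $1$ near $S_0$. Its gradient is supported in the set appearing in \eqref{shell}, and $\abs{\nabla\eta}\leq C\abs u/m$.

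We test the second equation of \eqref{zeta} with $(1-\eta)\phi$, which has compact support. Since $u\cdot\nabla\zeta=u\cdot\nabla\omega$ and $u\cdot\nabla\eta=0$,
\[
\int(1-\eta)\,\omega\,u\cdot\nabla\phi=\nu\int(1-\eta)\nabla\phi\cdot\nabla\zeta-\nu\int\phi\,\nabla\eta\cdot\nabla\zeta.
\]
On the left we use $\omega\,u\cdot\nabla\phi=b\cdot(u\cdot\nabla u)-\frac12b\cdot\nabla\abs u^2$. We integrate the first term by parts, and note that $\int b\cdot\nabla\abs u^2=0$ by the no-slip condition. This gives
\begin{align*}
\mathcal P_\phi(u)&=\int\eta\,u\cdot(u\cdot\nabla b)-\nu\int(1-\eta)\nabla\phi\cdot\nabla\zeta+\nu\int\phi\,\nabla\eta\cdot\nabla\zeta+\frac12\int\eta\,b\cdot\nabla\abs u^2\\
&=:J_1+J_2+J_3+J_4.
\end{align*}

The collar bound gives $\abs{J_1}\leq C\eps$. In $J_2$ we write $\nu\nabla\zeta=\nu\nabla\omega-\alpha\nabla\psi$ and move the derivative off $\omega$. As $\nu=\alpha\eps^2$,
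\[
\abs{J_2}\leq C\alpha\norm u+C\nu\norm\omega\left(1+\norm{\nabla\eta}\right)\leq C2^n\alpha.
\]
For $J_3$ we apply Proposition \ref{gradient} with $t_0=\pm\frac32m$ and $d=\frac12m$, so that $\mu\geq c2^{-n}$. We obtain
\[
\abs{J_3}\leq C\alpha\eps^2\cdot\frac{\eps^{1/2}}{m}\cdot2^{6n}\eps^{-3/2}\leq C2^{7n}\alpha.
\]

The Cauchy-Schwarz inequality shows only that $J_4$ is bounded. To make it small, we split $\abs u^2=\min(\abs u^2,v^2)+(\abs u^2-v^2)_+$ for a speed $v>0$. The slow part vanishes on the walls and is at most $v\abs u$. Integrating by parts and using \eqref{shell},
\[
\abs*{\int\eta\,b\cdot\nabla\min(\abs u^2,v^2)}=\abs*{\int\min(\abs u^2,v^2)\,b\cdot\nabla\eta}\leq\frac{Cv\eps}{mn}.
\]
For the fast part, Lemma \ref{cubic} gives
\[
\abs*{\int\eta\,b\cdot\nabla(\abs u^2-v^2)_+}\leq C\norm{\nabla u}\left(\frac1v\int_{\I\cap\{\abs\psi\leq2m\}}\abs u^3\right)^{1/2}\leq C\left(\frac{m}{v\eps}\right)^{1/2}.
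\]
The choice $v=n^{2/3}m/\eps$ yields $\abs{J_4}\leq Cn^{-1/3}$. Altogether
\[
\abs{\mathcal P_\phi(u)}\leq C\left(\eps+2^{7n}\alpha+n^{-1/3}\right),
\]
and we take $n=\lceil\frac18\abs{\log_2\alpha}\rceil$.
\end{proof}

\subsection{Detachment of the Wall Layer}

\begin{proof}[Proof of Theorem \ref{main}, Item \ref{i2}]
Fix $\alpha\leq\alpha_0$. We first show that, uniformly over steady solutions,
\begin{equation}\label{irrot}
\norm\omega_{L^2(\OO\setminus\mathcal W)}\to0\qquad\text{as }\nu\to0.
\end{equation}
Let $m=\eps^{1/5}$. For $1\leq k\leq70$, let $\Theta_k$ be the piecewise linear function that rises from $0$ to $1$ on $[km/72,(k+1)m/72]$ and is constant on either side. Put $\theta_k=\Theta_k(s)$ on $\mathcal W$ and $\theta_k=1$ elsewhere. These are first integrals vanishing near the walls, and $\theta_k=1$ on the support of $\nabla\theta_{k+1}$.

Let $X_k$ be the left hand side of \eqref{enstrophy} for $\theta=\theta_k$. Ladyzhenskaya's inequality and Proposition \ref{dissipation} give $\norm u_{L^4}^2\leq C\eps^{-1/2}$ and $\norm{\theta_k\omega}_{L^4}^2\leq C\eps^{-1}X_k$. Therefore
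\[
X_{k+1}\leq C\eps^2m^{-2}\norm u_{L^4}^2\norm{\theta_k\omega}_{L^4}^2\leq C\eps^{1/10}X_k.
\]
Lemma \ref{standard} gives $\norm u_{L^\infty}\leq C\alpha^{-1}\eps^{-3}$ for $\eps\leq1$, whence $X_1\leq C\alpha^{-2}\eps^{-6}$. Thus $X_{70}\to0$, which proves \eqref{irrot}.

For small $h>0$, fix a smooth function $\tilde\psi$ which equals $0$ within distance $h$ of $S_0$ and $1$ within distance $h$ of $S_1$, and satisfies $\norm{\nabla(\tilde\psi-\bar\psi)}\leq C\sqrt h$. Suppose that $\mathcal W$ lies within distance $h$ of the walls, for a sequence of steady solutions with $\nu\to0$. Testing \eqref{bern} with $\nabla^\perp\tilde\psi$ and using \eqref{irrot},
\[
\alpha\int\nabla(\psi-\bar\psi)\cdot\nabla\tilde\psi=\int\omega\,\nabla\psi\cdot\nabla^\perp\tilde\psi-\nu\int\omega\,\Delta\tilde\psi\longrightarrow0.
\]
Hence $\kappa(1-F)=\int\nabla(\bar\psi-\psi)\cdot\nabla\bar\psi\leq C\sqrt h+o(1)$. This contradicts Item \ref{i1} once $h$ is below a constant depending only on $\OO$.
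\end{proof}

\subsection{Consequences and Scope}

Steady solutions are equilibria of the time-dependent equation. Theorem \ref{main} and Proposition \ref{euler} therefore give the following.

\begin{corollary}
Let $\OO$ be non-symmetric and $\alpha\leq\alpha_0$, and add $\partial_tu$ to the left hand side of \eqref{NS}. For every $\nu>0$, the global attractor of this equation contains a point at $L^2$ distance at least $c$ from $\bar u$, and that point carries an invariant measure. By contrast, every classical solution of the Euler equation converges to $\bar u$ as $t\to\infty$.
\end{corollary}

By Item \ref{i3}, the dissipation of these flows vanishes in the whole domain, and hence in Kato's strip. So the dissipation conditions of \cite{kato,gc} do not imply convergence in the stationary problem. There is no conflict with those theorems, whose initial data are required to converge to the data of the smooth Euler flow.

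Small friction is equivalent to strong forcing, since $u/\alpha$ solves the equation with friction $1$, viscosity $\nu/\alpha$ and force $\bar u/\alpha$. Our proof uses that the force is curl-free and that there are exactly two walls. It does not treat a body with stagnation points, and it does not identify the separated flows which arise in the limit.

\section{Proofs of the A Priori Estimates}\label{s3}

\subsection{Level Curves}

The maximum principle restricts the level set $\{\zeta=\lambda\}$ of a regular value $\lambda$ of $\zeta$. If it contained a contractible closed curve, or two essential ones, then $\zeta$ would be constant on the enclosed region and $\lambda$ would be a critical value. Hence:
\begin{equation}\label{topology}
\parbox{0.85\textwidth}{at most one component of $\{\zeta=\lambda\}$ is closed, and such a component is essential; every other component leaves each compact subset of $\OO$.}
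\end{equation}
The next lemma shows that few level curves can cross a band of streamlines.

\begin{lemma}\label{crossing}
Let $\sigma,\sigma'$ be streamlines whose levels differ by at least $\delta>0$. Let $G\subset\OO$ be open and $Y=\int_G\abs{\nabla\zeta}^2$. Let $\Lambda$ be the set of regular values $\lambda$ of $\zeta$ for which an arc of $G\cap\{\zeta=\lambda\}$ joins $\sigma$ to $\sigma'$. Then the outer measure of $\Lambda$ satisfies
\[
\abs\Lambda\leq C\left(\sqrt{\frac{\nu Y}{\delta}}+\frac\nu\delta\int_{\sigma\cup\sigma'}\abs{\nabla\zeta}+\frac\alpha\delta\right).
\]
\end{lemma}

\begin{proof}
Suppose that $L:=\abs\Lambda>0$. By the coarea formula, the inequality
\[
\int_{G\cap\{\zeta=\lambda\}}\abs{\nabla\zeta}\leq2Y/L
\]
fails on a set of $\lambda$ of measure at most $L/2$. It therefore holds for two values $\lambda_1,\lambda_2\in\Lambda$ with $\abs{\lambda_1-\lambda_2}\geq L/4$.

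Shorten the two corresponding arcs so that they meet $\sigma\cup\sigma'$ only at their endpoints. Join them by an arc of $\sigma$ and an arc of $\sigma'$ to form a Jordan curve, and integrate the first equation of \eqref{zeta} around it. The term $\nabla B$ contributes nothing, and $\alpha\bar u$ contributes at most $\alpha\kappa$ in modulus. The term $\zeta\nabla\psi$ contributes nothing along the streamlines. Along the level arcs it contributes $\pm(\lambda_1-\lambda_2)$ times the difference of the two levels. Thus
\[
\frac{L\delta}4\leq\frac{4\nu Y}L+\nu\int_{\sigma\cup\sigma'}\abs{\nabla\zeta}+\alpha\kappa,
\]
which implies the claim.
\end{proof}

\subsection{The Gradient Estimate}

\begin{proof}[Proof of Proposition \ref{gradient}]
For $0<r\leq2d$ consider the band $A_r:=\I\cap\{\abs{\psi-t_0}<r\}$, whose closure is a compact subset of $\I$. Let $R_r$ be the union of $A_r$ with all the components of $\overline\OO\setminus A_r$ that contain no wall. The sets $R_r$ are open, have closure in $\I$, and increase with $r$.

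Call $r$ regular if $t_0\pm r$ are regular values of $\psi$. In that case $\partial R_r$ consists of streamlines in
\[
L_r:=\I\cap\{\abs{\psi-t_0}=r\}.
\]
Every point outside $R_r$ is connected to a wall outside $R_r$. Hence each component of $R_r$ is either a disc bounded by one contractible streamline, or an annulus bounded by two essential ones, and there is at most one annulus. Define
\[
Y(r):=\int_{R_r}\abs{\nabla\zeta}^2.
\]
Fix $0<r<r'\leq2d$ and a speed $V>0$, and write
\[
\delta:=r'-r=\xi\sqrt M\eps,\qquad y:=\eps^3Y(r').
\]
Note that $0<\xi\leq2$.

\medskip\noindent\textbf{Step 1: choice of levels.} For nonnegative $g$, the coarea formula gives
\[
\int_r^{r'}\left(\int_{L_\rho}g\right)d\rho\leq\int_{A_{r'}\setminus A_r}g\abs u.
\]
We apply this to four choices of $g$, with the Cauchy-Schwarz inequality and the collar bounds. For the last choice we also use Lemma \ref{cubic}, by which the integral of $\abs u^2$ over $(A_{r'}\setminus A_r)\cap\{\abs u>V\}$ is at most $6M\delta/V$. Chebyshev's inequality then provides regular $\rho_1<\rho_2<\rho_3$, in the first, third and last fifths of $(r,r')$ respectively, such that each $L=L_{\rho_j}$ satisfies
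\begin{align}
\int_L\abs{\nabla\zeta}&\leq C\xi^{-1}y^{1/2}\eps^{-2},\label{g1}\\
\int_L\abs\omega&\leq C\xi^{-1}M^{1/2}\eps^{-1},\label{g2}\\
\int_{L\cap\{\abs u\leq V\}}\abs\omega\abs{\nabla\zeta}&\leq CV\xi^{-1}y^{1/2}\eps^{-3},\label{g3}\\
\int_{L\cap\{\abs u>V\}}\abs{\nabla\zeta}&\leq CM^{1/4}(\xi V)^{-1/2}y^{1/2}\eps^{-2}.\label{g4}
\end{align}
The constants do not depend on $V$.

On each streamline $\sigma$ choose a point $x_\sigma$ where $\abs\omega$ is least, and put $c_\sigma:=\zeta(x_\sigma)$. Since $\psi$ is constant on $\sigma$,
\begin{equation}\label{csigma}
\abs{\zeta-c_\sigma}=\abs{\omega-\omega(x_\sigma)}\leq\min\left(\abs\omega,\ \osc_\sigma\zeta\right)\qquad\text{on }\sigma.
\end{equation}
Essential streamlines have length at least $\ell_0$, and levels in the band differ by at most $4d\leq4\sqrt M\eps$. So if $\sigma,\sigma'\subset L_{\rho_j}$ are essential, \eqref{g2} gives
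\begin{equation}\label{essential}
\abs{\omega(x_\sigma)}+\abs{c_\sigma-c_{\sigma'}}\leq C\xi^{-1}M^{1/2}\eps^{-1}.
\end{equation}

\medskip\noindent\textbf{Step 2: oscillation along streamlines.} We claim that every streamline $\sigma\subset\partial R_{\rho_1}$ satisfies
\begin{equation}\label{osc}
\osc_\sigma\zeta\leq C\eps^{-1}\left(M^{-1/4}\xi^{-2}y^{1/2}+M^{1/2}\xi^{-1}\right).
\end{equation}
Let $G_2\subset G_3$ be the components of $R_{\rho_2}$ and $R_{\rho_3}$ containing $\sigma$. Take a regular value $\lambda$ in the interval $\zeta(\sigma)$, and a component $\mathcal C$ of $\{\zeta=\lambda\}$ which meets $\sigma$. There are three cases.
\begin{enumerate}
\item[(a)] $\mathcal C$ meets $\partial G_2$. Then an arc of $\mathcal C$ in $\overline{G_2}$ joins $\sigma$ to one of the at most two boundary curves of $G_2$.
\end{enumerate}
If (a) fails, then by \eqref{topology} $\mathcal C$ is closed and essential. So $G_2$ is an annulus, with boundary curves $\sigma_1,\sigma_2$.
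\begin{enumerate}
\item[(b)] $\zeta$ takes the value $\lambda$ on some $\sigma_i$. The component of $\{\zeta=\lambda\}$ through such a point is not $\mathcal C$, so by \eqref{topology} it leaves $G_3$. An arc of it in $\overline{G_3}$ joins $\sigma_i$ to one of the two boundary curves of $G_3$.
\item[(c)] $\zeta-\lambda$ has no zero on $\sigma_1\cup\sigma_2$. It vanishes somewhere in $G_2$, so by the maximum principle its signs on $\sigma_1$ and $\sigma_2$ are opposite. Hence $\lambda$ lies between $c_{\sigma_1}$ and $c_{\sigma_2}$.
\end{enumerate}
Cases (a) and (b) involve at most six pairs of streamlines, and the levels in each pair differ by at least $\delta/5$. We apply Lemma \ref{crossing} to each pair with $G=R_{r'}$, using \eqref{g1}, $\nu\leq\eps^2$ and $\alpha\leq1$. The corresponding values $\lambda$ have measure at most
\[
C\eps^{-1}\left(M^{-1/4}\xi^{-1/2}y^{1/2}+M^{-1/2}\xi^{-2}y^{1/2}+M^{-1/2}\xi^{-1}\right).
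\]
The values in case (c) are bounded in measure by \eqref{essential}. The critical values of $\zeta$ are null by Sard's theorem, and \eqref{osc} follows.

\medskip\noindent\textbf{Step 3: absorption.} Multiply $u\cdot\nabla\zeta=\nu\Delta\zeta$ by $\zeta$ and integrate over $R_{\rho_1}$. The advective term vanishes, because the boundary consists of streamlines. With $n$ the outward normal and the sums taken over $\sigma\subset\partial R_{\rho_1}$,
\[
Y(r)\leq Y(\rho_1)=\sum_\sigma\int_\sigma(\zeta-c_\sigma)\,\partial_n\zeta+\sum_\sigma c_\sigma\int_\sigma\partial_n\zeta.
\]
By \eqref{flux}, only the two boundary curves of the annulus, if there is one, contribute to the second sum. Their fluxes are opposite, so \eqref{essential} bounds this sum by $C\xi^{-1}M^{1/2}\eps^{-3}$.

In the first sum we use \eqref{csigma}. Where $\abs u\leq V$ we bound $\abs{\zeta-c_\sigma}$ by $\abs\omega$ and apply \eqref{g3}. Where $\abs u>V$ we bound it by \eqref{osc} and apply \eqref{g4}. The result is
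\[
\eps^3Y(r)\leq C\left(V\xi^{-1}y^{1/2}+\xi^{-5/2}V^{-1/2}y+M^{3/4}\xi^{-3/2}V^{-1/2}y^{1/2}+M^{1/2}\xi^{-1}\right).
\]
Now take $V=C_1\xi^{-5}$, with $C_1$ so large that the second term contributes at most $y/4$. Young's inequality gives
\[
Y(r)\leq\frac12Y(r')+CM^{3/2}\eps^{-3}\left(\frac{\sqrt M\eps}{r'-r}\right)^{12}.
\]
The function $Y$ is bounded, since $\zeta$ is smooth. Lemma \ref{absorb} on $[d,2d]$ therefore yields $Y(d)\leq C\mu^{-12}M^{3/2}\eps^{-3}$, which implies \eqref{gradest}.

Finally let $t_0>0$ and $\mu=1$, and run Steps 1 and 2 with $r=d/2$ and $r'=d$. Then $\xi=\frac12$ and $y\leq CM^{3/2}$. The band $A_{\rho_1}$ separates the walls, because $0<t_0<t_*$, so $\partial R_{\rho_1}$ contains an essential streamline. On it, \eqref{essential} and \eqref{osc} give $\abs\omega\leq C\sqrt M\eps^{-1}$.
\end{proof}

\subsection{The Dissipation Estimate}

\begin{proof}[Proof of Proposition \ref{dissipation}]
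If $F<8\eps$ the claim follows from \eqref{balance}, so suppose that $F\geq8\eps$. Choose $m_0\in(F/8,F/4)$ such that, with $m_k:=4^{-k}m_0$, all the numbers $m_k$ and $F-m_k$ are regular values of $\psi$.

Let $\I_k$ be the collar bounded by the essential streamline of level $m_k$ nearest to $S_0$. Let $\I_k'$ be the region between $S_1$ and the essential streamline of level $F-m_k$ nearest to $S_1$. These two regions are disjoint, and they decrease with $k$. Set
\[
E_k:=\int_{\I_k\cup\I_k'}\abs u^2+\eps^2\norm{\nabla u}^2,\qquad K:=40\kappa.
\]
By \eqref{balance}, $E_k\leq\kappa F\leq Km_k$ for $k=0,1$. Since $E_k\geq\eps^2\norm{\nabla u}^2>0$, there is a first $k\geq2$ with $E_k>Km_k$. Write $m:=m_k$. We claim that
\begin{equation}\label{claim}
m\leq C_2\eps
\end{equation}
for a constant $C_2$ depending only on $\OO$.

This suffices. Indeed $m_0>\eps$, so there is a largest $j\leq k-1$ with $m_j\geq\eps$. Then $m_j\leq4\max(1,C_2)\eps$ and $E_j\leq Km_j$, so $\I_j$ is an $M_0$-collar for a suitable $M_0$.

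Suppose that \eqref{claim} fails, with $C_2$ large. As $E_{k-1}\leq4Km$, the region $\I_{k-1}$ is an $M$-collar of level $4m$ with $M:=4Km/\eps\geq1$. We apply Proposition \ref{gradient} with $t_0=2m$ and $\mu=1$, which is allowed because $d=2\sqrt{Km\eps}<m/2$. It gives an essential streamline in $\I_{k-1}$, of level $a_0\in(m,3m)$, on which
\begin{equation}\label{small}
\abs\omega\leq C\sqrt M\eps^{-1}\leq\frac{m}{2\eps^2}.
\end{equation}
The last inequality holds for $C_2$ large. By reflection, \eqref{small} also holds on an essential streamline in $\I_{k-1}'$ of level $F-a_1$, with $a_1\in(m,3m)$.

Let $\mathcal K$ be the annulus between these two curves. It is disjoint from $\I_k\cup\I_k'$. By the maximum principle for the vorticity equation, \eqref{small} holds throughout $\mathcal K$. Define a first integral by
\[
\chi:=\exp\left(-\frac1m\operatorname{dist}\left(\psi,\{a_0,F-a_1\}\right)\right)\ \text{ in }\mathcal K,\qquad\chi:=1\ \text{ elsewhere}.
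\]
Then $\abs{\nabla\chi}\leq\chi\abs u/m$, and \eqref{small} gives
\begin{equation}\label{chi}
\eps^2\abs\omega\abs{\nabla\chi}\leq\tfrac12\chi\abs u\qquad\text{almost everywhere in }\OO.
\end{equation}
The field $\chi\nabla\psi$ is the gradient of a Lipschitz function which is $0$ on $S_0$ and a constant at most $a_0+2m+a_1\leq8m$ on $S_1$. So \eqref{energy}, \eqref{green} and \eqref{chi} imply
\[
\frac12\int\chi\abs u^2+\eps^2\int\chi\omega^2\leq8\kappa m.
\]
Next, \eqref{enstrophy} with $\theta=1-\chi$ and \eqref{chi} imply
\[
\eps^2\int(1-\chi)^2\omega^2\leq\frac14\int\chi^2\abs u^2\leq4\kappa m.
\]
Since $1\leq2\chi+2(1-\chi)^2$, we obtain $\eps^2\norm\omega^2\leq24\kappa m$. Since $\chi=1$ on $\I_k\cup\I_k'$, the integral of $\abs u^2$ over this set is at most $16\kappa m$. Therefore $E_k\leq40\kappa m=Km$, contrary to the choice of $k$. This proves \eqref{claim}.
\end{proof}

\section{Appendix}\label{s4}

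Besides Sard's theorem, the coarea formula and the weak maximum principle, we have used the following two standard results.

\begin{lemma}\label{standard}
Equation \eqref{NS} has a weak solution in $W^{1,2}_\sigma$. Every such solution and its pressure are smooth on $\overline\OO$, and
\[
\norm u_{L^\infty}\leq C\nu^{-1}\left(1+\norm{\nabla u}^2\right).
\]
Moreover Ladyzhenskaya's inequality $\norm g_{L^4}^2\leq C\norm g\norm{\nabla g}$ holds for $g\in W^{1,2}_0(\OO)$.
\end{lemma}

\begin{proof}
See \cite{temam}, Chapters II and III; the friction term and periodicity require no change. The displayed bound is the $W^{2,3/2}$ estimate for the Stokes system, combined with $\norm{u\cdot\nabla u}_{L^{3/2}}\leq C\norm{\nabla u}^2$ and the embedding $W^{2,3/2}\subset L^\infty$.
\end{proof}

\begin{lemma}\label{absorb}
Let $Y$ be bounded and nonnegative on $[r_0,r_1]$. Suppose that $Y(r)\leq\frac12Y(r')+A(r'-r)^{-\beta}$ whenever $r_0\leq r<r'\leq r_1$, where $A,\beta>0$. Then $Y(r_0)\leq C_\beta A(r_1-r_0)^{-\beta}$.
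\end{lemma}

\begin{proof}
This is \cite{gg}, Lemma 1.1.
\end{proof}

\end{document}
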